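\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{propos}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem*{thma*}{Theorem A}
\newtheorem*{thmb*}{Theorem B}
\newtheorem*{thmc*}{Theorem C}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\sk}{\mathsf k}
\newcommand{\sL}{\mathsf L}
\newcommand{\sK}{\mathsf K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\vare}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SU}{SU}

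\begin{document}

\title[A polynomial bound for geodesic surfaces]{A polynomial bound for totally geodesic surfaces in non-arithmetic hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The totally geodesic surfaces in a non-arithmetic hyperbolic $3$-manifold $M$ of finite volume are shown to have total area at most $(2+\vol M)^C$, where $C$ is an absolute constant.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\subset\PSL_2(\CC)$ be a torsion-free lattice and let $M=\Gamma\backslash\HH$. The numbers $\tr^2\gamma$ generate a number field $\sk$, the \emph{invariant trace field}, and the squares of the elements of $\Gamma$ generate a quaternion algebra over $\sk$. These data detect arithmeticity, see~\cite[Thm.~8.3.2]{MR}.

\begin{thma*}
The lattice $\Gamma$ is arithmetic if and only if its traces are algebraic integers, $\sk$ has exactly one complex place, and the quaternion algebra is ramified at every real place of $\sk$.
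\end{thma*}

By a \emph{totally geodesic surface} in $M$ we mean a quotient ${\rm Stab}_\Gamma(P)\backslash P$ of finite area, where $P\subset\HH$ is a plane taken up to the action of $\Gamma$. Reid and McMullen asked whether an abundance of such surfaces forces arithmeticity. Margulis and Mohammadi~\cite{MM} answered this for closed $3$-manifolds. Bader, Fisher, Miller, and Stover~\cite{BFMS} treated finite volume and all dimensions. Hybrid manifolds had been handled earlier in~\cite{FLMS}.

\begin{thmb*}[Finiteness]
If $M$ is not arithmetic, it contains only finitely many totally geodesic surfaces.
\end{thmb*}

Both proofs rest on the limiting distribution of an infinite sequence of surfaces~\cite{MS}, and neither bounds the number of surfaces or their areas. For one class of manifolds, Lindenstrauss and Mohammadi~\cite{LM} obtained a bound.

\begin{thmc*}
Suppose $M$ is glued, along a totally geodesic surface $\Sigma$, from two pieces of non-commensurable arithmetic manifolds, as in the construction of Gromov and Piatetski-Shapiro. Then $M$ contains at most
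\[
L\bigl({\rm area}(\Sigma)\vol(M)\eta^{-1}\kappa^{-1}\bigr)^{L/\kappa^4}
\]
totally geodesic surfaces. Here $L$ is absolute, $\eta$ is the injectivity radius of a compact core, and $\kappa$ is the mixing exponent of the frame bundle.
\end{thmc*}

For complex submanifolds of non-arithmetic ball quotients, where the Hodge theory of~\cite{BU} is available, Hu and Zhang~\cite{HZ} recently bounded the number of maximal totally geodesic submanifolds linearly in the volume. In real dimension three, exact counts are known for special families, see~\cite{LP}.

\subsection*{Area and volume}
We prove a bound for all non-arithmetic $3$-manifolds.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. If $M$ is a non-arithmetic hyperbolic $3$-manifold of finite volume, then the sum of the areas of all totally geodesic surfaces in $M$ is at most
\[
(2+\vol M)^C .
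\]
\end{thm}

Each surface has area at least $2\pi$, so their number obeys the same bound. There is no dependence on the injectivity radius, the spectral gap, or the trace field. Finite covers show that the growth cannot be slower than linear. The proof is by contradiction, and we do not extract a value for $C$.

Since Dehn filling decreases volume, a single bound serves for all non-arithmetic fillings of a given cusped manifold. By~\cite{Reid} and~\cite{La}, we also get an absolute $C'$ for which the following holds. If a hyperbolic knot other than the figure-eight has a diagram with $t$ twist regions, then its complement contains at most $t^{C'}$ totally geodesic surfaces.

\subsection*{Rigidity at a logarithmic scale}
The proof uses neither Theorem~B nor Ratner's theorems. It shares its starting point with~\cite{MM}. Each place of a number field gives a pair of representations $\rho_1,\rho_2$ of $\Gamma$ into $\PGL_2$, and each surface gives a M\"obius transformation which intertwines their restrictions. In~\cite{MM} the graphs of these transformations are studied through a measurable boundary map. We work instead with loops of length $O(\log\vol M)$ based at one point. Proposition~\ref{prop:main} says that on such loops $\rho_1$ and $\rho_2$ are nearly bounded or nearly the given representation, unless a certain determinant is very small. The product formula then reduces Theorem~\ref{thm:main} to Theorem~A, see~\S\ref{sec:three}.

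The dynamical input is Lemma~\ref{lem:main}. Roughly, a point of the target which is chosen equivariantly far along a geodesic in the surface is independent of the past of that geodesic.

Several tools are borrowed. The passage from a Margulis function~\cite{EMM} through a projection estimate to equidistribution follows~\cite{LM}, and the use of unipotent shearing to get approximate invariance goes back to Margulis and Ratner, see also~\cite{EMV}. Decoupling was applied to restricted projections in~\cite{GGGHMW}. Almost laws enter the product formula as in the proof by Chen, Hurtado, and Lee~\cite{CHL} of Breuillard's height gap theorem~\cite{Br}. Other debts are noted where they occur.

\section{Preliminaries and notation}

Let $G=\PSL_2(\CC)$, $H=\PSL_2(\R)$, and $X=\Gamma\backslash G$. Put
\[
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad u_z=\begin{pmatrix}1&z\\0&1\end{pmatrix}.
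\]
An element of $\Gamma$ is identified with either of its lifts of determinant one. For two vectors in a plane, $\langle p,q\rangle$ denotes their determinant.

\subsection{Asymptotic conventions}\label{sec:conv}
Suppose Theorem~\ref{thm:main} is false. For each $\iota\in\mathbb N$ there is then a non-arithmetic manifold $M$, of volume $V$, with a finite collection of totally geodesic surfaces of total area $A>(2+V)^{\iota^2}$. Put $Q=(2+V)^\iota$, so that
\[
V\le Q,\qquad Q\to\infty,\qquad \log A/\log Q\to\infty .
\]
Let $\cP$ be the set of planes in $\HH$ lying over these surfaces, taken with both orientations.

Fix a non-principal ultrafilter on $\mathbb N$. From now on every object is a sequence indexed by $\iota$, the index is suppressed, and all assertions and limits are taken along the ultrafilter. We will show that $M$ is arithmetic.

A number is \emph{fixed} if it does not depend on $\iota$. Implied constants are fixed, but they may depend on earlier choices unless we call them absolute. A quantity is \emph{tame} if its size is at most $Q^{O(1)}$. It is \emph{negligible} if its size is at most $Q^{-B}$ for every fixed $B$. Two principles will be used.
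\begin{itemize}
\item An estimate which holds for every sequence of choices holds uniformly, since it holds for a worst choice.
\item If an inequality with a parameter $R$ holds for $R=B\log Q$ for every fixed $B$, then it holds for some $R$ with $R/\log Q\to\infty$ and $R=o(\log A)$. We call this the \emph{diagonal argument}.
\end{itemize}

\subsection{Thick points and short elements}
Fix $\vare_0$ with $2\vare_0$ smaller than the Margulis constant. A point of $\HH$ is \emph{thick} if the injectivity radius at its image is at least $\vare_0$. The thick points form a connected set, whose complement is a disjoint union of tubes and horoballs. Let $\dep(y)$ be the distance from $y$ to this set. The thick part of $M$ is covered by $O(V)$ balls of radius $\vare_0$. So, for thick $x$, the group $\Gamma$ is generated by elements $\gamma$ for which $x$ is joined to $\gamma x$ by a chain of $O(V)$ thick points with steps $O(1)$.

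Let $x$ be thick. Any ball of radius $r$ contains $O(e^{2r})$ points of $\Gamma x$. A point is \emph{within reach} of $x$ if its distance from $x$ is $O(\log Q)$, and $\gamma\in\Gamma$ is \emph{short} (at $x$) if $\gamma x$ is within reach of $x$.

When $x$ is given, we use coordinates in which $\SU(2)$ fixes $x$, and the visual metric from $x$ on $\mathbb S^2$. The directions of $\gamma x$ and $\gamma^{-1}x$ are the \emph{attracting} and \emph{repelling directions} of $\gamma$. A point at distance $\delta$ from the repelling direction is sent by $\gamma$ to within $O(e^{-d(x,\gamma x)}/\delta)$ of the attracting one.

\begin{lemma}\label{lem:steer}
Let $x$ be thick, $z^\pm\in\mathbb S^2$, and $r\ge\log Q$. There is $\gamma\in\Gamma$ with $r\le d(x,\gamma x)\le C_0r$ whose attracting and repelling directions are within $e^{-r}$ of $z^+$ and $z^-$. Here $C_0$ is absolute.
\end{lemma}

\begin{proof}
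We may lose additive constants in $r$. The points whose distance from $x$ lies in $[10r-1,10r]$ and whose direction is within $e^{-r}$ of $z^+$ fill a volume $\gg e^{18r}$. So some $\Gamma$-orbit has $\gg e^{17r}$ points among them. If $y$ is one of these, there are $\gg e^{17r}$ elements $\gamma_+$ with $d(\gamma_+x,y)\le10r$. All but $O(e^{4r})$ of them satisfy $d(x,\gamma_+x)\ge2r$. For these the Gromov product $(\gamma_+x|y)_x$ is at least $r-1$, so the attracting direction is $z^++O(e^{-r})$.

Produce elements $\gamma_-$ from $z^-$ in the same way. Only $O(re^{2r})$ points of $\Gamma x$ lie within $r$ of a segment of length $20r$. Hence we can choose $\gamma_+$ and $\gamma_-$ so that $\gamma_\pm^{-1}x$ is at distance at least $r$ from $[x,\gamma_\mp^{-1}x]$. Then $\gamma=\gamma_+\gamma_-^{-1}$ satisfies $(\gamma^{\pm1}x|\gamma_\pm x)_x\ge r-O(1)$.
\end{proof}

\subsection{Elements in general position}
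Fix distinct points $z_1^\pm,z_2^\pm,\ldots$ of $\mathbb S^2$, and let $E_i$ be a matrix of norm one with image $z_i^+$ and kernel $z_i^-$. The matrices $E\otimes\bar E$ with $E$ of rank one span ${\rm M}_4(\CC)$. A generic choice therefore makes any $16$ of the $E_i\otimes\bar E_i$ linearly independent, and no four of the $z_i^+$ concyclic.

Let $N$ be a sufficiently large absolute constant. For each thick $x$, apply Lemma~\ref{lem:steer} to $z_i^\pm$ with $r=\log Q$ to get elements $\beta_i=\beta_i(x)$, $1\le i\le N$. We make these choices $\Gamma$-equivariantly. Up to a phase, $\beta_i/\|\beta_i\|=E_i+o(1)$. Hence $|\tr\beta_i|\to\infty$, the axis of $\beta_1$ passes within $O(1)$ of $x$, and $\beta_1,\beta_2$ freely generate a Schottky group. Moreover
\[
\Delta_x:=\prod_{|I|=16}\det\bigl((\beta_i\otimes\bar\beta_i)_{i\in I}\bigr)^2\quad\text{satisfies}\quad|\Delta_x|\ge1 ,
\]
where each $\beta_i\otimes\bar\beta_i$ is viewed as a vector in $\CC^{16}$.

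\subsection{The number field $\sL$ and its places}
Let $\sL=\sk\bar\sk$. Up to sign, each factor of $\Delta_x$ is the Gram determinant $\det(|\tr\beta_i\beta_j|^2)$. Since $(\tr\gamma)\gamma=\gamma^2+1$ lies in the quaternion algebra, expanding this determinant gives $\Delta_x\in\sL$. For the same reason, $\Gamma$ is conjugate into $\PGL_2(\sk')$ for a quadratic extension $\sk'$ of $\sk$. We use this conjugate in the next definitions.

Let $v$ be a place of $\sL$, and extend it to an embedding $\sigma_v$ of $\bar{\mathbb Q}$. If $v$ is Archimedean, let $\sK=\CC$ with its usual absolute value. If $v$ is finite, with residue field of order $q_v$, a uniformizer of $\sL_v$ has absolute value $q_v^{-1}$. In this case let $\sK$ be a ramified quadratic extension of the completion of $\sk'\bar\sk'$, so that $[\sK:\sL_v]\le8$. The product formula holds with complex places counted twice. Put
\[
\rho_1(\gamma)=\sigma_v(\gamma),\qquad \rho_2(\gamma)=\sigma_v(\bar\gamma).
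\]
These are matrices of determinant one, and they define representations into $\PGL_2(\sK)$. We write $\rho_0$ for the inclusion of $\Gamma$ in $G$, with the norm given by $x$.

For $P\in\cP$, consider the M\"obius transformation which agrees with complex conjugation on $\partial P$. It is the only one conjugating $\gamma$ to $\bar\gamma$ for all $\gamma\in{\rm Stab}_\Gamma(P)$, so it is defined over $\sk'\bar\sk'$. Its image $g_P\in\PGL_2(\sK)$ under $\sigma_v$ satisfies
\begin{equation}\label{eq:gP}
g_{\gamma P}=\rho_2(\gamma)\,g_P\,\rho_1(\gamma)^{-1}\qquad(\gamma\in\Gamma).
\end{equation}

Let $\cT$ be $\HH$ or the tree of $\PGL_2(\sK)$. In the second case $\rho_j(\Gamma)$ preserves the types of vertices, by the choice of $\sK$. A \emph{base point} is a pair $o=(o^1,o^2)$ of points of $\cT$, required to be vertices if $\cT$ is a tree. It gives norms for $\rho_1$ and $\rho_2$, and chordal metrics on the projective spaces. We scale $\cT$ so that $d(o^j,\rho_j(\gamma)o^j)=2\log\|\rho_j(\gamma)\|$. For thick $x$ put
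\[
\ell_v(x)=\min_o\ \max\bigl\{\log\|\rho_j(\gamma)\|: j=1,2,\ d(x,\gamma x)\le C_0\log Q\bigr\},
\]
and put $S=S_v(x)=Qe^{\ell_v(x)}$. Choose a minimizing base point $o(x)$ equivariantly.

\begin{lemma}\label{lem:gp}
Suppose that for some base point and some $S'\ge Q$ we have $\|\rho_j(\beta_i)\|\le S'^{\,O(1)}$ and $|\Delta_x|_v\ge S'^{\,-O(1)}$. Then there is a fixed $B_0$ as follows. If $\rho$ is $\rho_1$, $\rho_2$, or $\rho_1\otimes\rho_2$, and $f$ is a linear functional on matrices, then
\[
|f(\rho(\beta_i))|\ge S'^{\,-B_0}\|f\|\quad\text{for all but at most $15$ indices $i$.}
\]
The same holds for $\rho_0$, with $Q$ in place of $S'$.
\end{lemma}

\begin{proof}
Each determinant occurring in $\Delta_x$ has size at most $S'^{\,O(1)}$ at $v$, hence at least $S'^{\,-O(1)}$. Cramer's rule gives the claim for $\rho_1\otimes\rho_2$. For a single factor, tensor $f$ with a functional of norm one. For $\rho_0$, use $|\Delta_x|\ge1$.
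\end{proof}

\section{Galois conjugates on short elements}\label{sec:three}

We state the two results from which Theorem~\ref{thm:main} follows, and then deduce the theorem.

\begin{propos}\label{prop:main}
Let $x$ be thick, and let $v$ be a place with $|\Delta_x|_v\ge S^{-O(1)}$. Then one of the following holds.
\begin{enumerate}
\item For every $R=O(\log Q)$ and $j=1,2$, some point of $\cT$ is moved a negligible distance by all $\rho_j(\gamma)$ with $d(x,\gamma x)\le R$. If $v$ is finite, these elements fix a vertex.
\item The place $v$ is Archimedean, and there are isometries $h_1,h_2$ of $\HH$, exactly one of which preserves orientation, such that $h_j^{-1}\rho_j(\gamma)h_j$ is negligibly close to $\gamma$ for every short $\gamma$.
\end{enumerate}
\end{propos}

\begin{lemma}\label{lem:chain}
Let $v$ be a place, with $q_v$ tame if $v$ is finite. Let $x_0,\ldots,x_l$ be thick points with base points $o_0,\ldots,o_l$, where $l$ is tame. Assume that $d(x_i,x_{i+1})$ and $d(o_i,o_{i+1})$ are $O(\log Q)$. Assume also that, for some fixed $B$ and all $i$, we have $|\Delta_{x_i}|_v\ge Q^{-B}$, and $\|\rho_j(\gamma)\|\le Q^B$ in the norms of $o_i$ whenever $\gamma$ is short at $x_i$. Then $d(o_0,o_l)=O(\log Q)$.
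\end{lemma}

The lemma is proved in \S\ref{sec:mainlemma} and the proposition in \S\ref{sec:proofprop}.

\subsection{Three kinds of places}
By a theorem of Thom~\cite{Th}, there are nontrivial words $w$ in two letters whose values on $\SU(2)^2$ are all as close to the identity as we wish. We may take $w$ in the commutator subgroup. Then
\[
\Xi_x=\Delta_x\cdot\bigl(\tr w(\beta_1,\beta_2)-2\bigr)
\]
is a nonzero element of $\sL$. Fix $w$ so that this expression has size at most $1/20$ whenever unitary matrices are substituted for the $\beta_i$ and the $\bar\beta_i$.

Let $B_*$ be a large absolute constant. Call $v$ \emph{degenerate} at $x$ if $|\Delta_x|_v<S^{-B_*}$. Call it \emph{standard} at $x$ if it is Archimedean and
\[
|\Delta_x|_v\ge1/2,\qquad \ell_v(x)\le C_0\log Q,\qquad|\tr\rho_1(\beta_1)|\ge3 .
\]
Call the remaining places \emph{bounded} at $x$.

Alternative~(2) of Proposition~\ref{prop:main} makes $v$ standard at every thick point within reach of $x$. Alternative~(1) prevents $v$ from being standard at $x$. So standard places satisfy~(2) and bounded places satisfy~(1), uniformly. With an absolute $C_1$, independent of $B_*$, we get
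\begin{equation}\label{eq:Xi}
|\Xi_x|_v\le\begin{cases}
Q^{C_1}&v\text{ standard},\\
1/10&v\text{ bounded and Archimedean},\\
1&v\text{ bounded and finite},\\
S^{C_1-B_*}&v\text{ degenerate}.
\end{cases}
\end{equation}

\begin{lemma}\label{lem:tubes}
Every Margulis tube of $M$ has radius $O(\log Q)$.
\end{lemma}

\begin{proof}
Let $x$ lie on the boundary of a tube of radius $R$, and suppose $R/\log Q\to\infty$. Some $\gamma\ne1$ whose axis is the core of the tube moves $x$ by $2\vare_0$. The displacement formula gives
\[
0<|\tr^2\gamma-4|\le4\sinh^2\vare_0/\sinh^2R,
\]
which is negligible. By~\eqref{eq:Xi}, the nonzero number $\Xi_x(\tr^2\gamma-4)$ has absolute value at most $1$ at every place, and less than $1$ at the Archimedean ones. This contradicts the product formula.
\end{proof}

\begin{lemma}\label{lem:standard}
If $v$ is standard at some thick point, then $\sigma_v$ restricts to the identity or to complex conjugation on each of $\sk$ and $\bar\sk$.
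\end{lemma}

\begin{proof}
By connectedness, $v$ is standard at every thick $x$. Let $h_x$ be the isometry given by alternative~(2) for $\rho_1$, chosen so that $h_{\gamma x}=\rho_1(\gamma)h_x\gamma^{-1}$. If $x'$ is within reach of $x$, then $h_x^{-1}h_{x'}$ moves the attracting fixed points of the $\beta_i(x)$ negligibly. Four of these are uniformly far from being concyclic, so $h_x^{-1}h_{x'}$ is negligibly close to the identity.

Consider a horoball of the thin part. Place its center at $\infty$, with the thick point $x=(0,1)$ on its boundary. Its lattice of translations has shortest vector $\asymp1$ and covolume $O(V)$, so it has a basis of short elements. Their images under $\rho_1$ are commuting parabolics. After a negligible change of $h_x$, the representation $h_x^{-1}\rho_1h_x$ therefore sends the translation by $z$ to the translation by $Lz$. Here $L$ is real linear and negligibly close to the identity. On the horoball we use the map $(z,t)\mapsto h_x(Lz,t)$, which is equivariant for the cusp group.

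By Lemma~\ref{lem:tubes}, the complement of the horoballs is covered by balls of radius $O(\log Q)$ about the points $x$ of an invariant net in the thick part. On the doubles of these balls we use the maps $h_x$. All these maps are negligibly $C^1$-close on overlaps. Average them in the hyperboloid model, using an invariant partition of unity with tame gradients. We get a $\rho_1$-equivariant map $\HH\to\HH$ whose differential is everywhere within $o(1)$ of an isometry.

Such a map is a covering, hence a diffeomorphism. So $\rho_1$ is an isomorphism onto a lattice. By Mostow--Prasad rigidity it is induced by an isometry, which gives the claim for $\sk$. The same argument for $\rho_2$ gives it for $\bar\sk$.
\end{proof}

Thus at most four embeddings of $\sL$ in $\CC$ give standard places. If $B_*>5C_1$, the product formula and~\eqref{eq:Xi} show that no place is degenerate at any thick $x$, and that
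\begin{equation}\label{eq:degree}
[\sL:\mathbb Q]\ll\log Q,\qquad |\Delta_x|_v\ge Q^{-4C_1}\quad\text{for all finite }v .
\end{equation}
The implied constant is absolute.

\begin{lemma}\label{lem:integral}
The traces of $\Gamma$ are algebraic integers.
\end{lemma}

\begin{proof}
Let $v$ be finite. It is bounded at every thick $x$, so $\ell_v(x)=0$. Suppose the $\rho_j(\beta_i)$ fix a vertex at distance $D$ from $o^j(x)$. In an adapted basis they are integral and have lower left entries of size at most $e^{-D}$. Hence $|\Delta_x|_v\le e^{-D}$.

If $x'$ is within reach of $x$, the $\beta_i(x)$ and the $\beta_i(x')$ have a common fixed vertex. Therefore
\begin{equation}\label{eq:neighbor}
d(o^j(x),o^j(x'))\le-\log|\Delta_x|_v-\log|\Delta_{x'}|_v\le8C_1\log Q .
\end{equation}
If $|\Delta_x|_v=1$ for all $x$, then $o(x)$ is constant, and $\Gamma$ fixes it.

Otherwise $q_v$ is tame, by~\eqref{eq:degree}. Taking $x'=\gamma x$ in~\eqref{eq:neighbor} bounds the norms of short elements. So Lemma~\ref{lem:chain} applies to every chain of tamely many thick points with steps $O(1)$. Let $\gamma$ be one of the generators of $\Gamma$ described in \S2, or a product of two of them. Then $\rho_1(\gamma)^{\lceil Q\rceil}$ moves $o^1(x)$ by $O(\log Q)$, so $\rho_1(\gamma)$ is elliptic. By~\cite[\S I.6.5]{Se}, $\rho_1(\Gamma)$ fixes a vertex.

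In both cases $|\tr^2\gamma|_v\le1$ for all $\gamma\in\Gamma$.
\end{proof}

The next proof is a small instance of the determinant method, cf.~\cite{BP}.

\begin{lemma}\label{lem:real}
Every embedding $\sigma:\sk\to\CC$ other than the identity and complex conjugation is real, and the quaternion algebra is ramified at $\sigma$.
\end{lemma}

\begin{proof}
Fix a thick $x$. By Lemma~\ref{lem:standard}, each such $\sigma$ comes from a bounded place. In this proof $C$ denotes absolute constants. Let $R=B\log Q$ with $B$ fixed and large.

Suppose $\sigma$ is not real. By volume, there is $y\in B(x,R)$ with $d(\gamma_ix,y)\le R$ for $\gg e^{2R}/V$ elements $\gamma_i$. Put $b=\beta_1^2-\beta_1^{-2}$ and $b_i=\gamma_ib\gamma_i^{-1}$. Each value $b_i$ occurs $O(R)$ times, so there are at least $e^{2R}Q^{-C}$ distinct ones.

The numbers $\tr(b_ib_j)$ are integers of $\sk$. They have size at most $e^{2R}Q^C$, as one sees using the norm at $y$. They have size $O(1)$ at each bounded place. Let $n$ be a nonzero value of a given integer polynomial in these numbers. Its norm is at least one, so~\eqref{eq:degree} gives
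\begin{equation}\label{eq:norm}
|n|\,|\sigma n|\ge Q^{-C}.
\end{equation}
Here we used that $\sigma\neq\bar\sigma$.

After a conjugation, the matrices $\sigma b_i$ lie negligibly close to a round sphere in $\mathfrak{su}(2)$. Its radius is $O(1)$, and is at least $Q^{-C}$ by~\eqref{eq:norm} applied to $\tr b^2$. Some cap of radius $r=e^{-0.8R}$ accounts for at least $e^{0.4R}Q^{-C}$ of them.

Take four points in this cap, and let $n$ be the Gram determinant of their three differences. The cap has height at most $r^2Q^C$, so $|\sigma n|\le r^8Q^C$. Also $|n|\le e^{6R}Q^C$. Hence $n=0$ by~\eqref{eq:norm}. So the points of the cap lie in a complex affine plane. They are then negligibly close to a real affine plane, and hence to a curve of length $O(r)$.

Two distinct ones are therefore within $e^{-1.2R}Q^C$ of each other. For these, $n=\tr(b_i-b_j)^2$ satisfies $|n||\sigma n|\le e^{-0.4R}Q^C$, so $n=0$. Then $b_i$ and $b_j$ share an eigenvector. Since $\Gamma$ is discrete they share both, so $b_j=-b_i$ and $n=4\tr b^2\ne0$. This contradiction shows that $\sigma$ is real.

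Suppose the algebra splits at $\sigma$. Then $\rho_1(\Gamma)$ preserves a plane in $\HH$, and by projection we may take the almost fixed point of alternative~(1) on that plane. The $\rho_1(\beta_i)$ then permute the endpoints of the normal line at this point, up to a negligible error. So, in a suitable orthonormal basis, one matrix entry is negligible for half of the indices $i$. This contradicts Lemma~\ref{lem:gp}, applied with $S'=Q$ and with the almost fixed points as base point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:integral} and~\ref{lem:real} and Theorem~A, $M$ is arithmetic. This contradicts the assumption made in \S\ref{sec:conv}.
\end{proof}

\section{The dimension of the periodic measure}

The estimates of this section do not involve $Q$. Identify $G/H$ with the space of oriented planes, and with the unit spacelike vectors in $\R^{3,1}$. Let $P_0$ be the base plane. Put $Y=\{g\in G:gP_0\in\cP\}$. Let $\mu$ be the $H$-invariant probability measure on $\Gamma\backslash Y$ given by area; we also write $\mu$ for its lift to $G$. Haar measure $dg$ is normalized so that $X$ has mass $V$. For $r\le1/10$ put
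\[
D_r(g)=\frac{\#\{P\in\cP:|g^{-1}P-P_0|\le r\}}{Ar^3},\qquad F(\lambda)=\|D_{1/\lambda}\|_{L^{6/5}(X)} .
\]
Up to constant factors in its value and in $r$, the function $D_r$ is the smoothing of $\mu$ at scale $r$. A covering argument gives $F(\lambda)\asymp F(\lambda')$ when $\lambda\asymp\lambda'$.

\begin{propos}\label{prop:dim}
For every $\eta>0$ and $10\le\lambda\le A^{1/17}$ we have $F(\lambda)\ll_\eta\lambda^\eta$.
\end{propos}

Given $T=e^t$, put $h_s=u_sa_{-t}$ for $s\in[0,1]$. The $H$-modules $P_0^\perp$ and $i\,\mathfrak{sl}_2(\R)$ are isomorphic and self-dual. We identify them with the real quadratic polynomials $\xi$, so that
\begin{equation}\label{eq:coords}
h_s^{-1}\xi\ \text{ has coordinates }\ \bigl(T\xi(s),\ \xi'(s),\ T^{-1}\xi''\bigr).
\end{equation}
Let $w(g,P)$ be the projection of $g^{-1}P$ to $P_0^\perp$. Then $w(gh,P)=h^{-1}w(g,P)$ for $h\in H$.

\begin{lemma}\label{lem:initial}
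We have $\mu\{\dep>s\}\le e^{-s}$, and $F(\lambda)\ll\lambda^{4/9}$ for $10\le\lambda\le A$.
\end{lemma}

\begin{proof}
On each surface, every component of $\{\dep>s\}$ lifts to a quotient of $\mathbb H^2$ by a cyclic or trivial group. There area is at most perimeter. The coarea formula gives the first claim.

A ball of radius $R$ about $y$ covers its image in $M$ with multiplicity $O_R(e^{4\dep y})$. So it meets $O_R(Ae^{4\dep y})$ planes of $\cP$. For $g\in Y$ let
\[
f(g)=\sum_{0<|g^{-1}P-P_0|\le1/10}|w(g,P)|^{-1/3}.
\]
By~\eqref{eq:coords}, $\int_0^1|h_s^{-1}w|^{-1/3}ds\ll T^{-1/3}|w|^{-1/3}$. With $T$ a large absolute constant we obtain
\[
\int_0^1f(gh_s)\,ds\le\tfrac12f(g)+O(Ae^{4\dep g}).
\]
Take fifth roots, apply Jensen's inequality, and integrate against $\mu$, truncating $f$ first. Since $\int e^{4\dep/5}d\mu\ll1$, this gives $\int f^{1/5}d\mu\ll A^{1/5}$. Hence, for small $r$,
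\[
\int_XD_r^{6/5}dg\ll\int_XD_{O(r)}^{1/5}\,d\mu\ll\int_X\Bigl(\frac{1+r^{1/3}f}{Ar^3}\Bigr)^{1/5}d\mu\ll\Bigl(\frac{A^{-1}+r^{1/3}}{r^3}\Bigr)^{1/5}.
\]
The second claim follows.
\end{proof}

We use decoupling for the cone~\cite[Thm.~1.2]{BD} in the following form. Divide $[0,1]$ into intervals $I$ of length $1/\lambda$ with centers $s_I$. Suppose $G_I$ has Fourier support in
\[
\theta_I=\{\xi:|\xi(s_I)|\ll\lambda^{-1},\ |\xi'(s_I)|\ll1,\ |\xi''|\asymp\lambda\}.
\]
Then $\|\sum G_I\|_6\ll_\vare\lambda^\vare(\sum\|G_I\|_6^2)^{1/2}$.

Fix a Schwartz function $k\ge0$ on $\R^3$ with compact Fourier support and with $k\ge1$ on a large fixed ball. Put $k_s=k\circ h_s^{-1}$ and $p=6/5$.

\begin{lemma}\label{lem:plank}
Let $J$ be a large power of $2$, and let $T$ be large in terms of $J$. For a finite measure $\nu$ on $\R^3$ put $\nu_r(w)=r^{-3}\nu(B(w,r))$. Then
\[
\Bigl(\int_0^1\|\nu*k_s\|_p^2\,ds\Bigr)^{1/2}\ll\|\nu_J\|_p+\sum_{J\le2^j\ll T}2^{-35j/72}\|\nu_{2^{-j}}\|_p ,
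\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
We have $\|k_s\|_1\ll1$, and $k_s$ has Fourier support in
\[
\Pi_s=\{|\xi(s)|\ll T^{-1},\ |\xi'(s)|\ll1,\ |\xi''|\ll T\}.
\]
Split $\nu$ into Littlewood--Paley pieces. A piece with frequencies $O(1/r)$ has $L^p$ norm $\ll\|\nu_r\|_p$. The frequencies below $2/J$ give the first term.

If $|\xi|\ge1/J$, then $\xi\in\Pi_s$ for a set of $s$ of measure $\ll(J/T)^{1/2}$. By Plancherel and interpolation with $L^1$, the frequencies between $1/J$ and $2J$ contribute $\ll(J/T)^{1/12}\|\nu_{1/J}\|_p$. For large $T$ this is absorbed by the term with $2^j=J$.

Now let $|\xi|\asymp\lambda=2^j$, where $J\le\lambda\ll T$. For $s\in I$, this part of $\Pi_s$ lies in $\theta_I$. Test against functions $G_s$ with $\int\|G_s\|_6^2\,ds=1$. Let $G_I$ be the part of $\int_IG_s*k_s(-\,\cdot)\,ds$ at frequency $\lambda$. By Cauchy--Schwarz, $\sum\|G_I\|_6^2\ll1/\lambda$. Decoupling with $\vare=1/72$ gives $\|\sum G_I\|_6\ll\lambda^{-35/72}$, and duality finishes the proof.
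\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dim}]
Let $r=1/\lambda$ be small in terms of $T$, and put $r_1=Tr$. For $g\in G$, let $\nu^g$ give mass $1/A$ to each point $w(g,P)$ with $|g^{-1}P-P_0|\le Cr_1$, where $C$ is large and absolute. For $|w_0|\ll r_1$ we have
\[
w(g\exp w_0,P)=w(g,P)-w_0+O(r_1^2),
\]
and the error is much smaller than $r/T$. Therefore
\[
D_r(g\exp(w_0)h_s)\ll r^{-3}\bigl(\nu^g*k_s(\cdot/r)\bigr)(w_0)\qquad\text{for }|w_0|\le r_1 .
\]
Likewise, for $r/T\ll r'\le Jr$ we have $\nu^g_{r'}(w_0)\ll D_{2r'}(g\exp w_0)$, and $\nu^g_{r'}$ is supported in $|w_0|\ll r_1$.

Apply Lemma~\ref{lem:plank}, rescaled by $r$, to $\nu^g$, and take $L^p$ norms over $g\in X$. Haar measure is invariant under $\exp(w_0)h_s$, and $p<2$. So
\begin{equation}\label{eq:recursion}
F(\lambda)\ll F(\lambda/J)+\sum_{J\le2^j\ll T}2^{-35j/72}F(2^j\lambda)\qquad(\lambda\ge\lambda_0(T)),
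\end{equation}
with an absolute implied constant.

Assume $\eta<1/3$, and put $W(\lambda)=\lambda^\eta+A^{-1/36}\lambda^{17/36}$. Let $M_*$ be the supremum of $F/W$ on $[10,A]$. By Lemma~\ref{lem:initial}, $F/W\ll_T1$ when $\lambda\le\lambda_0(T)$ or $\lambda\gg A/T$. For the other values of $\lambda$, \eqref{eq:recursion} gives $F/W\ll(J^{-\eta}+J^{-1/72})M_*$. Choosing $J$ large in terms of $\eta$, we get $M_*\ll_\eta1$. Finally, $W(\lambda)\le2\lambda^\eta$ for $\lambda\le A^{1/17}$.
\end{proof}

\section{The main lemma}\label{sec:mainlemma}

From now on $x$ is thick, and $T=e^t$ satisfies
\[
t/\log Q\to\infty,\qquad T\le A^{1/34}.
\]
We consider a $\Gamma$-space $\Omega$ and a function $\psi:\Omega\to[0,1]$ of one of two types.
\begin{itemize}
\item[(a)] $\Omega=\PP^1(\sK)$, with the action of $\rho_1$ or $\rho_2$, and $\psi$ is $1$ or a \emph{bump}. For finite $v$, a bump is the indicator function of a ball. For $\sK=\CC$, it is a M\"obius translate of a fixed smooth function which equals $1$ on $|z|\le1$ and vanishes on $|z|\ge2$.
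\item[(b)] $\Omega=\PP({\rm M}_2(\sK))$, with the action~\eqref{eq:gP}, and $\psi$ is $1$-Lipschitz. Here we assume that $\|\rho_j(\gamma)\|$ is tame for $d(x,\gamma x)\le3t$, and that $q_v$ is tame if $v$ is finite.
\end{itemize}
A \emph{marker} is any $\Gamma$-equivariant Borel map $\zeta:Y\to\Omega$. It defines a measure $\mu_\psi\le\mu$ on $G$ by
\[
\mu_\psi(\varphi)=\int_G\int_0^1\varphi(g)\,\psi\bigl(\zeta(gh_s^{-1})\bigr)\,ds\,d\mu(g).
\]
We say that $g\in G$ is within reach if $gx$ is within reach of $x$.

\begin{lemma}[Main Lemma]\label{lem:main}
There is an absolute $c>0$ as follows. Let $Z$ be a left-invariant unit vector field tangent to $\{u_z:z\in\CC\}$, and let $\varphi\in C_c^2(G)$ be supported within reach. Then
\[
|\mu_\psi(Z\varphi)|\le T^{-c}\|\varphi\|_{C^2}.
\]
\end{lemma}

\begin{proof}
Let $\|\varphi\|_{C^2}=1$, and write $a\lesssim b$ for $a\le Q^{O(1)}b$. Put
\[
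c_\gamma(g)=\int_0^1Z\varphi(\gamma^{-1}gh_s)\,ds,\qquad\cE(g)=\sup_{\omega\in\Omega}\Bigl|\sum_{\gamma\in\Gamma}c_\gamma(g)\psi(\gamma^{-1}\omega)\Bigr| .
\]
The function $\cE$ is $\Gamma$-invariant, $\cE\lesssim1$, and its Lipschitz constant is $\lesssim T$. By unfolding and the $H$-invariance of $\mu$, we have $|\mu_\psi(Z\varphi)|\le\int_X\cE\,d\mu$.

Since $h_su_z=h_{s+z/T}$ for real $z$, we have $\cE\lesssim1/T$ when $Z$ is the real direction. So assume $Z$ is the imaginary direction, which is the first coordinate in~\eqref{eq:coords}. We claim that for every unit ball $\mathcal B\subset G$,
\begin{equation}\label{eq:haar}
\int_{\mathcal B}\cE\,dg\lesssim T^{-c'}
\end{equation}
with $c'>0$ absolute. Granting this, $\|\cE\|_{L^6(X)}\lesssim T^{-c'/6}$. Smooth $\mu$ at scale $T^{-2}$, and apply H\"older's inequality and Proposition~\ref{prop:dim}. This gives $\int\cE\,d\mu\lesssim T^{-1}+T^{2\eta-c'/6}$, and the lemma follows.

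\smallskip
\emph{Step 1: one sequence of coefficients.} If $|b_\gamma|\ll1$, then
\begin{equation}\label{eq:one}
\Bigl\|\sum_\gamma b_\gamma c_\gamma\Bigr\|_{L^2(\mathcal B)}\lesssim T^{-1/3}.
\end{equation}
Indeed, $\Phi=\sum b_\gamma\varphi(\gamma^{-1}\cdot)$ has $C^2$ norm $\lesssim1$. With $\phi$ a smooth cutoff for $\mathcal B$, consider
\[
I(s,s')=\int\phi(g)\,Z\Phi(gh_s)\,Z\Phi(gh_{s'})\,dg .
\]
Let $W$ be the vector field given by the polynomial $\xi(y)=(y-s')/(T(s-s'))$, and put $\delta=1/(T|s-s'|)$. Then $|W|\ll\delta$. By~\eqref{eq:coords}, ${\rm Ad}(h_s^{-1})W=Z+O(\delta)$ and ${\rm Ad}(h_{s'}^{-1})W=O(\delta)$. Integrating by parts along $W$ gives $|I(s,s')|\lesssim\min(1,\delta)$. Integration in $s$ and $s'$ gives~\eqref{eq:one}.

\smallskip
Let $y\in\HH$ lie under the center of $\mathcal B$. Only the elements $\gamma$ with $d(y,\gamma x)=t+O(\log Q)$ contribute to $\cE$ on $\mathcal B$. Let $\mathcal G$ be the set of these elements, so that $|\mathcal G|\lesssim T^2$.

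\smallskip
\emph{Step 2: type {\rm(b)}.} Fix $\gamma_0\in\mathcal G$. For $\gamma\in\mathcal G$, the functions $\psi(\gamma^{-1}\gamma_0\,\cdot)$ have tame Lipschitz constants. The space $\Omega$ has a $\delta$-net of size $\lesssim\delta^{-24}$. So the left side of~\eqref{eq:haar} is $\lesssim\delta+\delta^{-24}T^{-1/3}$, by~\eqref{eq:one}. Take $\delta$ to be a small negative power of $T$.

\smallskip
\emph{Step 3: type {\rm(a)}.} We argue as for the Glivenko--Cantelli theorem. Each function $\psi(\gamma^{-1}\cdot)$ is the distribution function of a signed measure $m_\gamma$ on $[-\infty,\infty]^2$, of total variation $O(1)$. For finite $v$, this is seen by embedding $\PP^1(\sK)$ in a line so that all balls become intervals. For $\sK=\CC$, the function has the form $\psi_1(az+b)$ with $a>0$ and $\psi_1$ bounded in $C^2(\mathbb S^2)$. We then take its mixed second derivative, together with an atom at $(-\infty,-\infty)$.

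The measure $\bar m=T^{-2}\sum_{\mathcal G}|m_\gamma|$ has tame mass. Cut each axis at $O(1/\delta)$ points, so that each resulting open horizontal or vertical strip $\Sigma$ has $\bar m(\Sigma)\lesssim\delta$. There are $O(\delta^{-2})$ quadrants bounded by cuts, with open or closed sides. Any quadrant differs from one of these by a subset of two strips. By~\eqref{eq:one},
\[
\int_{\mathcal B}\cE\,dg\lesssim\delta^{-2}T^{-1/3}+\Bigl(\sum_\Sigma\int_{\mathcal B}\cE_\Sigma^2\,dg\Bigr)^{1/2},\qquad\cE_\Sigma=\sum_\gamma|c_\gamma|\,|m_\gamma|(\Sigma).
\]

For $z\in\mathbb S^2$, consider the point at distance $t$ from $y$ toward $z$. Let $\Psi(z)$ be the sum of $|m_\gamma|(\Sigma)$ over those $\gamma\in\mathcal G$ with $\gamma x$ within $O(\log Q)$ of this point. Then $\Psi\lesssim1$, and $\int\Psi\lesssim\delta$ for the visual measure at $y$. Also $\cE_\Sigma(g)\lesssim\int_0^1\Psi(g\cdot s)\,ds$, where $s$ is viewed as a point of $\mathbb S^2$.

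For $g$ uniform in $\mathcal B$, the point $g\cdot s$ has bounded density, and the pair $(g\cdot s,g\cdot s')$ has density $O(|s-s'|^{-2})$. Hence
\[
\int_{\mathcal B}\cE_\Sigma^2\,dg\lesssim\iint\min\bigl(\delta,\ \delta^2|s-s'|^{-2}\bigr)\,ds\,ds'\ll\delta^{3/2}.
\]
So the left side of~\eqref{eq:haar} is $\lesssim\delta^{-2}T^{-1/3}+\delta^{1/4}$, which proves the claim.
\end{proof}

\begin{cor}\label{cor:equi}
Let $\psi=1$, or let $\psi$ be of type {\rm(b)} with the marker $\zeta(g)=g_{gP_0}$. There is a constant $c_\psi$ such that
\[
\mu_\psi(\varphi)=c_\psi\int\varphi\,dg+O\bigl(T^{-c/2}\|\varphi\|_{C^2}\bigr)
\]
for all $\varphi$ supported within reach. Moreover $c_1$ and $1/c_1$ are tame.
\end{cor}

\begin{proof}
Here $\mu_\psi$ is $H$-invariant. The Lie algebra of $G$ is spanned by that of $H$ and three $H$-conjugates of the imaginary direction. So Lemma~\ref{lem:main} holds, up to a constant, for all $Z$. A function of mean zero supported within reach is a sum of derivatives $Z_i\varphi_i$ of functions supported within reach, with a tame loss in the $C^2$ norm. This gives the first claim.

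The constants $c_1$ at neighboring thick points differ negligibly, and so all of them do. Since $\mu\{\dep\le1\}\ge1/2$, they satisfy $1/V\ll c_1\ll1$.
\end{proof}

The next argument is a quantitative form of Furstenberg's lemma on measures on projective space~\cite{Fu}.

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
By the diagonal argument, choose $T$ so that (b) applies at every $x_i$. For $y\in\HH$, let $\mathfrak m_y$ be the law of $g_{gP_0}\in\PP({\rm M}_2(\sK))$, where $g$ is distributed by $\mu$ weighted by a fixed smooth radial cutoff about $y$. Then $\mathfrak m_{\gamma y}=\gamma\mathfrak m_y$. By Corollary~\ref{cor:equi}, if $y$ is within reach of $x_i$, then $\mathfrak m_y$ is negligibly close to $\mathfrak m_{x_i}$ in the Wasserstein metric of $o_i$.

In particular $\mathfrak m_{x_i}$ is almost invariant under the elements $\beta_1(x_i),\ldots,\beta_N(x_i)$. By Lemma~\ref{lem:gp}, at most $15$ of these send a given point very close to a given hyperplane. Averaging, we find a fixed $B_1$ such that $\mathfrak m_{x_i}$ gives mass at most $1/10$ to the $Q^{-B_1}$-neighborhood of any hyperplane, in the metric of $o_i$.

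Let $B_2$ be fixed and large, and suppose $i$ is the first index with $d(o_0,o_i)>B_2\log Q$. The metrics of $o_0,\ldots,o_i$ agree up to tame factors, so $\mathfrak m_{x_i}$ is negligibly close to $\mathfrak m_{x_0}$. Choose a basis of ${\rm M}_2(\sK)$ orthogonal for the norms of both $o_0$ and $o_i$. If $B_2$ is large, the complement of the $Q^{-B_1}$-neighborhood of one coordinate hyperplane for $o_i$ lies in the $Q^{-2B_1}$-neighborhood of another for $o_0$. So $\mathfrak m_{x_0}$ gives mass at least $0.8$ to the $Q^{-B_1}$-neighborhood of a hyperplane. This is a contradiction.
\end{proof}

\section{Planes avoiding marked sets}

Call $F_1,\ldots,F_N\subset\cP$ a \emph{marked family} if there are markers $\zeta,\zeta'$ of type (a), and bumps $\psi_k,\psi_k'$ with $\sum_k\psi_k\le15$ and $\sum_k\psi'_k\le15$, such that
\[
\psi_k(\zeta(g))+\psi_k'(\zeta'(g))\ge1\quad\text{whenever }gP_0\in F_k\text{ and }d(x,gx)\le1.2\,t .
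\]
Fix such a family in this section.

A random pointed circle $(C,y)$, with $y\in C\subset\mathbb S^2$, is \emph{tame} if the radius of $C$ is at least $Q^{-O(1)}$ and its law has a density with tame Lipschitz norm. Short elements preserve tameness. If $p$ is the density of $C$ with respect to the invariant measure on circles, put
\[
[F]_C=\sum_{P\in F}p(\partial P)\Big/\sum_{P\in\cP}p(\partial P)\qquad(F\subset\cP).
\]
This is a probability measure on $\cP$, and $[\gamma F]_{\gamma C}=[F]_C$.

\begin{lemma}\label{lem:pencil}
There are functions $f_k\ge0$ on the space of tangent lines of $\mathbb S^2$, with $\sum_kf_k\le31$, such that for every tame $(C,y)$,
\[
[F_k]_C\le\EE f_k(T_yC)+o(1).
\]
\end{lemma}

\begin{proof}
Put $\mu_k=\mu_{\psi_k}+\mu_{\psi_k'}$, formed with the respective markers. Within reach, $\mu_k$ dominates the part of $\mu$ lying over $F_k$, and $\sum\mu_k\le30\mu$. Let $\tilde f_k$ be the convolution of $\mu_k/c_1$ on the left with a smooth approximate identity at scale $T^{-c/100}$. By Lemma~\ref{lem:main} and Corollary~\ref{cor:equi}, we have $\sum\tilde f_k\le31$ and $\tilde f_k(gu_z)=\tilde f_k(g)+o(1)$, for $g$ within reach and tame $z$.

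Orient $C$ at random and write $(C,y)=g\cdot(\partial P_0,\infty)$, where $g=\kappa a_\tau u_z$ with $\kappa$ unitary. The element $\kappa$ records exactly the point $y$ and the direction of $C$ there. We are free to choose $\tau$ and ${\rm Re}\,z$. Give them independent fixed smooth laws on $[0,1]$. Then $g$ has a tame Lipschitz density $\varphi$, supported within reach, and
\[
[F_k]_C\le\mu_k(\varphi)/\mu(\varphi)=\EE\tilde f_k(g)+o(1)=\EE\tilde f_k(\kappa a_\tau)+o(1).
\]
Define $f_k$ by averaging $\tilde f_k(\kappa a_\tau)$ over $\tau$ and over the two orientations.
\end{proof}

For a vector $s$, let $\mathsf n_s$ be the nilpotent map $w\mapsto\langle s,w\rangle s$.

\begin{lemma}\label{lem:fork}
Let $I_0\subset\{1,\ldots,200\}$. For $i\in I_0$ and $k\le N$, let $\delta_{ik}$ be a short element with $\|\delta_{ik}\|\to\infty$ and with attracting direction $z_i^++o(1)$. Then there are an index $k$, a unit vector $s\in\CC^2$, and $\vare=Q^{-O(1)}$ as follows. For distinct $i,i'\in I_0$ put $F=\delta_{ik}F_k\cup\delta_{i'k}F_k$.
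\begin{enumerate}
\item $F\ne\cP$.
\item There is an angle $\theta_{ii'}$ such that $F\cup\Theta F\ne\cP$ for every short $\Theta$ of the form
\[
\Theta=b\,(\mathsf n_s+O(\vare)),\qquad|\arg b^2-\theta_{ii'}|\le\vare .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $k$ with $\int f_k\ll1/N$, and put $f^i=f_k\circ\delta_{ik}^{-1}$. Take a smooth law of bounded density on a cap opposite the repelling direction of $\delta_{ik}$. Let $y_i$ be distributed by its image under $\delta_{ik}$. Then $y_i=z_i^++o(1)$, and $y_i$ has a tame smooth density. Let $\xi$ have a fixed smooth law, supported away from $z_1^+,\ldots,z_{200}^+$. Take all these points independent.

Let $C$ be the circle through $y_i,y_{i'},\xi$. Given $y_i$ and $y_{i'}$, its direction at $y_i$ has bounded density. So $\EE f^i(T_{y_i}C)\ll1/N$, with a constant independent of $N$. Lemma~\ref{lem:pencil} gives $[F]_C<1$, which proves~(1).

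Since $N$ is large, we can also fix a value of $\xi$ for which the conditional expectations of $f^i(T_{y_i}C)$, summed over all ordered pairs $(i,i')$, total at most $10^{-3}$. Rotate so that $\xi=\infty$, and let $s=(1,0)$. The circle through $y_i,y_{i'},\xi$ is now a random line
\[
L=\{{\rm Im}(e^{-\sqrt{-1}\,\theta}z)=a\},
\]
oriented from $y_i$ to $y_{i'}$. The parameters $\theta$, $a$ and the positions of the two marked points are bounded, and they have a tame smooth joint density.

Let $L'$ be an independent copy, with parameters $\theta',a'$. Let $\Phi$ be the sum of the four values of $f^i$ and $f^{i'}$ on the tangents to $L$ and $L'$ at the corresponding marked points. Then $\EE\Phi\le2\cdot10^{-3}$. By Markov's inequality there is an angle $\theta_*$ at which $\theta+\theta'$ has density at least $1/100$ and
\begin{equation}\label{eq:cond}
\EE(\Phi\mid\theta+\theta'=\theta_*)\le1/100 .
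\end{equation}
Put $\theta_{ii'}=\theta_*+\pi$.

Let $\Theta$ be as in~(2). It factors as $\Theta=n_1jn_2$, where $n_1,n_2$ are lower triangular unipotents within $O(\vare)$ of the identity and $j(z)=\Lambda/z$. Here $\Lambda=-b^2(1+O(\vare))$ is tame, and $|\Lambda|\gg1/\vare$ because $\det\Theta=1$. Condition on $\theta+\theta'=\arg\Lambda$, and consider the circle $C_0$ with equation
\[
{\rm Im}(e^{-\sqrt{-1}\,\theta}z)-a+a'|z|^2/|\Lambda|=0 .
\]
Substitution shows that $jC_0$ has the same equation with $(\theta,a)$ and $(\theta',a')$ exchanged. Put $C^*=n_1C_0$. On bounded sets, $C^*$ is $O(\vare)$-close to $L$, and $\Theta^{-1}C^*$ is $O(\vare)$-close to $L'$. Transfer the marked points to these circles by nearest point projection. We get four tame random pointed circles.

For given $a'$, the tangent line to $C^*$ at a marked point is the image of the corresponding tangent line to $L$ under a map which is $C^1$-close to the identity, with error $O(\vare)$. The same holds for $\Theta^{-1}C^*$ and $L'$. The conditional densities have tame Lipschitz norms, and $\arg\Lambda=\theta_*+O(\vare)$. So if $\vare$ is a small enough power of $Q$, each of the four tangent lines has, up to $o(1)$ in total variation, the law it has in~\eqref{eq:cond}. Lemma~\ref{lem:pencil} now gives $[F\cup\Theta F]_{C^*}\le1/100+o(1)$.
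\end{proof}

\section{Proof of Proposition~\ref{prop:main}}\label{sec:proofprop}

Use the base point $o(x)$, and put $S_0=Q$ and $S_1=S_2=S$. Lemma~\ref{lem:gp} applies with $S'=S$. For $j=1,2$, call $\rho_j$ \emph{slow} if there is a fixed $B$ with $\|\rho_j(\gamma)\|\le S^B$ for all short $\gamma$.

\begin{lemma}\label{lem:slow}
If $\rho_1$ and $\rho_2$ are slow, then alternative~{\rm(1)} holds.
\end{lemma}

\begin{proof}
We use a circumcenter argument, cf.~\cite{BF}. Let $\Sigma\ni1$ be a finite set of isometries of $\cT$, and let $r_n$ and $c_n$ be the circumradius and circumcenter of $\Sigma^no$. For $g\in\Sigma$ we have $d(gc_n,c_{n+1})^2\le r_{n+1}^2-r_n^2$. Summing over $n<l$, we find a point moved at most $2r_l/\sqrt l$ by $\Sigma$. In the tree, a nearest vertex is moved at most twice as far, because types are preserved.

First let $\Sigma$ be the image of the elements with $d(x,\gamma x)\le C_0\log Q$, and let $l$ be fixed. We get $\ell_v(x)\ll B\log S/\sqrt l$. As $l$ is arbitrary, $\ell_v(x)=o(\log S)$, so $S$ is tame.

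If $v$ is finite and $q_v$ is not tame, then every tame norm $\|\rho_j(\gamma)\|$ equals $1$, and we are done. Otherwise let $\Sigma$ be the image of the elements with $d(x,\gamma x)\le R$. For such elements $\gamma_1,\ldots,\gamma_l$, apply Lemma~\ref{lem:chain} to $x_i=\gamma_1\cdots\gamma_ix$. It gives $r_l=O(\log Q)$ for every tame $l$, and~(1) follows.
\end{proof}

\subsection{A contracting element}\label{sec:alpha}
Assume from now on that some $\rho_j$ is not slow. Let $\mathcal J$ consist of $0$ and the indices which are not slow. For $j\in\mathcal J$ take a short $\gamma_j$ with $\|\rho_j(\gamma_j)\|\ge S_j^B$, where $B$ is large. Put $\gamma_j=1$ for $j\notin\mathcal J$.

Let $\alpha=\gamma_0\beta\gamma_1\beta'\gamma_2\beta''$, with $\beta,\beta',\beta''$ chosen in turn among the $\beta_i$. By Lemma~\ref{lem:gp}, we can arrange that for all $j\in\mathcal J$ the norms multiply up to a factor $S_j^{O(1)}$, and that $|\tr\rho_j(\alpha)|\ge S_j^{-O(1)}\|\rho_j(\alpha)\|$. Then $\rho_j(\alpha)$ has an eigenvalue $\lambda_j$ with $|\lambda_j|\ge S_j$. Its attracting and repelling unit eigenvectors $e_j,e_j'$ satisfy $|\langle e_j,e_j'\rangle|\ge S_j^{-O(1)}$. If $\pi_j^\pm$ are the corresponding projections, then
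\begin{equation}\label{eq:power}
\rho_j(\alpha)^{\pm n}=\lambda_j^n\bigl(\pi_j^\pm+O(S_j^{O(1)-2n})\bigr).
\end{equation}

For $j\in\mathcal J\setminus\{0\}$, let $B_k^j\subset\PP^1(\sK)$ be the ball of radius $S^{-B_1}$ about $\rho_j(\beta_k)^{-1}e_j'$. If $B_1$ is fixed and large, then by Lemma~\ref{lem:gp} there are bumps equal to $1$ on these balls whose sum over $k$ is at most $15$.

For a large fixed $n$, put $\delta_{ik}=\beta_i\alpha^n\beta_k$. By~\eqref{eq:power},
\begin{equation}\label{eq:contract}
\rho_j(\delta_{ik})\bigl(\PP^1(\sK)\setminus B_k^j\bigr)\ \text{ lies within $S^{-n}$ of }\ p_{ij}:=\rho_j(\beta_i)e_j .
\end{equation}
For all $i$ with at most one exception, $\beta_ie_0$ has direction $z_i^++o(1)$. Let $I_0$ consist of those $i\le200$ which are not exceptional. Then the $\delta_{ik}$ satisfy the hypotheses of Lemma~\ref{lem:fork}.

Finally, for $g\in G$ let $\gamma_gx$ be a point of $\Gamma x$ nearest to $gx$, chosen in a Borel and equivariant way.

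\begin{lemma}\label{lem:both}
Neither $\rho_1$ nor $\rho_2$ is slow.
\end{lemma}

\begin{proof}
By symmetry, suppose $\rho_2$ is slow, with exponent $B$, and $\rho_1$ is not. By the diagonal argument, choose $T$ so that $\|\rho_2(\gamma)\|\le S^B$ for $d(x,\gamma x)\le3t$. Let $F_k$ be the set of $P$ for which $g_P(\PP^1(\sK)\setminus B_k^1)$ has diameter less than $S^{-2B}$.

Take two points $q$ of $\PP^1(\sK)$ at distance $1$ from each other, and the two markers $g\mapsto g_{gP_0}^{-1}\rho_2(\gamma_g)q$. If $d(x,gx)\le1.2\,t$, the two points $\rho_2(\gamma_g)q$ are at least $S^{-2B}$ apart. So if also $gP_0\in F_k$, one of the markers lies in $B_k^1$. Hence the family is marked.

By Lemma~\ref{lem:gp}, choose $i,i'\in I_0$ with $p_{i1}$ and $p_{i'1}$ at distance at least $S^{-O(1)}$. By Lemma~\ref{lem:fork}(1) and~\eqref{eq:contract}, some $g_P$ maps each of the two $S^{-n}$-balls about these points onto a set of diameter at least $S^{-4B}$. So $g_P$ changes a cross-ratio of size at most $S^{O(1)-2n}$ into one of size at least $S^{-8B}$. The exponents $O(1)$ and $B$ do not depend on $n$, and this is absurd for large $n$.
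\end{proof}

\subsection{Two phases}
Now $\mathcal J=\{0,1,2\}$. For $\delta\in\Gamma$ put $c_j(\delta)=\langle e_j,\rho_j(\delta)e_j\rangle$. Call a short $\delta$ \emph{admissible} if
\[
|c_j(\delta)|\ge S_j^{-O(1)}\|\rho_j(\delta)\|\qquad(j=0,1,2).
\]
For such $\delta$ put
\[
\theta(\delta)=c_0(\delta)/\overline{c_0(\delta)}\in\mathbb S^1,\qquad\chi(\delta)=c_1(\delta)^2/c_2(\delta)^2\in\sK^\times .
\]
We will show that $\chi$ is essentially a power of $\theta$.

Call short elements $p,p'$ \emph{separated} if $p^{-1}p'$ is admissible, and write
\[
[p,p']_j=c_j(p^{-1}p')=\langle\rho_j(p)e_j,\rho_j(p')e_j\rangle .
\]
Given $z\in\mathbb S^2$ and a fixed $B$, let $\gamma_z$ be given by Lemma~\ref{lem:steer} with $z^+=z$, and with $r$ a sufficiently large multiple of $\log Q$. Let $\beta$ be uniform among the $\beta_i$. We call $\gamma_z\beta$ a \emph{random pointer} to $z$. By Lemma~\ref{lem:gp}, each of the following has probability $1-O(1/N)$.
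\begin{itemize}
\item The direction of $\gamma_z\beta e_0$ is within $Q^{-B}$ of $z$.
\item Two independent random pointers are separated.
\end{itemize}

The next lemma uses non-linearity of a phase in the manner of Dolgopyat~\cite{Do}.

\begin{lemma}\label{lem:dense}
There is an absolute $r_0$ as follows. For every fixed $B$ and every $u\in\mathbb S^1$ there are admissible $\delta_1,\ldots,\delta_{r_0}$ with $|\prod\theta(\delta_i)-u|\le Q^{-B}$.
\end{lemma}

\begin{proof}
Let $z,z'$ be independent and uniform on the circles $|z|=2$ and $|z'|=1$. Let $p,p'$ be independent random pointers to them. Outside an event of probability $O(1/N)$, the element $p^{-1}p'$ is admissible, and $\theta(p^{-1}p')$ is within $Q^{-B-1}$ of
\[
U=U_1U_2\,e^{i\phi(\arg z'-\arg z)},\qquad\phi(y)=2\arg(2-e^{iy}).
\]
Here $U_1$ and $U_2$ are phases depending only on $(z,p)$ and on $(z',p')$, respectively.

By Plancherel, $|\EE U^m|$ is at most the largest modulus $\kappa_m$ of a Fourier coefficient of $e^{im\phi}$. The function $\phi$ is analytic and not affine. So $\kappa_m<1$ for $m\ne0$, and $\kappa_m$ decays like a power of $|m|$ by van der Corput's lemma. Choose an absolute $r$ with $\sum_{m\ne0}\kappa_m^r<1/10$. The product of $r$ independent copies of $U$ then has density at most $1.1$.

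Since $N$ is large, with probability at least $0.9$ none of the $r$ copies is exceptional. So the non-exceptional products cover more than half of the circle, and every $u$ is a product of two of them. Take $r_0=2r$.
\end{proof}

\begin{lemma}\label{lem:relation}
For every fixed $B$ there is a fixed $B'$ as follows. Let $r$ be fixed, and let $\delta_1,\ldots,\delta_r$ and $\delta_1',\ldots,\delta_r'$ be admissible. Then
\[
\Bigl|\prod\frac{\theta(\delta_l)}{\theta(\delta_l')}-1\Bigr|\le Q^{-B'}\quad\Longrightarrow\quad\Bigl|\prod\frac{\chi(\delta_l)}{\chi(\delta_l')}-1\Bigr|\le S^{-B}.
\]
\end{lemma}

\begin{proof}
Let $F_k$ be the set of $P$ such that $g_P$ maps $\PP^1(\sK)\setminus B_k^1$ into $B_k^2$. This family is marked: take $\zeta'(g)=\rho_2(\gamma_g)0$ and $\zeta(g)=g_{gP_0}^{-1}\zeta'(g)$. Take $n$ in \S\ref{sec:alpha} large in terms of $B$, and let $k,s,\vare$ be given by Lemma~\ref{lem:fork}.

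Choose a pointer $\gamma_*$ such that $\gamma_*e_0$ has direction within $\vare$ of $s$, and $|\rho_j(\gamma_*)e_j|\ge S_j^{-O(1)}\|\rho_j(\gamma_*)\|$ for all $j$. Let $s_j$ be a unit vector along $\rho_j(\gamma_*)e_j$, with $s_0=s+O(\vare)$. By Lemma~\ref{lem:gp}, choose $i,i'\in I_0$ such that, for $j=1,2$, the three points $p_{ij},p_{i'j},s_j$ are at mutual distance at least $S^{-O(1)}$. This exponent does not depend on $n$.

Choose $\beta$ among the $\beta_i$ with $|\langle e_j',\rho_j(\beta)e_j'\rangle|\ge S_j^{-O(1)}$ for all $j$. Put $\varpi=\alpha^{n'}\beta\alpha^{-n'}$, where $n'$ is fixed and will be chosen last. By~\eqref{eq:power}, $\rho_j(\varpi)$ is a scalar multiple of $\mathsf n_{e_j}+O(S_j^{O(1)-2n'})$.

For admissible $\delta_1,\ldots,\delta_{r'}$, where $r'=r+r_0$, consider the short element
\[
\Theta=\gamma_*\,\varpi\,\delta_1\,\varpi\,\delta_2\cdots\delta_{r'}\,\varpi\,\gamma_*^{-1}.
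\]
Since $\mathsf n_{e_j}\rho_j(\delta)\mathsf n_{e_j}=c_j(\delta)\mathsf n_{e_j}$, for large $n'$ we have
\[
\rho_j(\Theta)=b_j\bigl(\mathsf n_{s_j}+O(S_j^{-n'})\bigr),\qquad b_j=\kappa_j\prod_lc_j(\delta_l),
\]
where $\kappa_j$ does not depend on the $\delta_l$. So there is $u_*\in\mathbb S^1$, not depending on the $\delta_l$, such that Lemma~\ref{lem:fork}(2) applies whenever $|\prod\theta(\delta_l)-u_*|\le\vare/2$.

In that case there is $P\notin F\cup\Theta F$. By~\eqref{eq:gP} and~\eqref{eq:contract}, there are then quadruples
\[
\bigl(y_j,\ y_j',\ \rho_j(\Theta)w_j,\ \rho_j(\Theta)w_j'\bigr),\qquad j=1,2,
\]
such that $g_P$ maps the first to the second. Here $y_j,w_j$ are within $S^{-n}$ of $p_{ij}$, and $y_j',w_j'$ are within $S^{-n}$ of $p_{i'j}$. Since $\det\rho_j(\Theta)=1$, the cross-ratio of the $j$-th quadruple is
\[
\frac{\langle y_j,y_j'\rangle\langle w_j,w_j'\rangle}{\langle y_j,\rho_j(\Theta)w_j\rangle\langle y_j',\rho_j(\Theta)w_j'\rangle}
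=\frac{1+O(S^{O(1)-n})}{b_j^2}\cdot\frac{\langle p_{ij},p_{i'j}\rangle^2}{\langle p_{ij},s_j\rangle^2\langle p_{i'j},s_j\rangle^2}.
\]
The two cross-ratios are equal. So there is $\chi_*$, not depending on the $\delta_l$, such that
\begin{equation}\label{eq:star}
\Bigl|\prod_{l\le r'}\theta(\delta_l)-u_*\Bigr|\le\frac\vare2\quad\Longrightarrow\quad\prod_{l\le r'}\chi(\delta_l)=\chi_*\bigl(1+O(S^{-B-1})\bigr).
\end{equation}

Choose $B'$ with $Q^{-B'}\le\vare/4$. The elements supplied by Lemma~\ref{lem:dense} at precision $\vare/4$ are admissible uniformly in $u$. Take $n'$ large enough for them and for the two given lists. Append the same $r_0$ elements to both lists, so that both satisfy the hypothesis of~\eqref{eq:star}. The lemma follows.
\end{proof}

Write $a\approx b$ if $|a/b-1|\le S^{-B}$ for every fixed $B$.

\begin{lemma}\label{lem:character}
There are a scalar $\kappa$ and a tame integer $m$, with $m=0$ if $v$ is finite, such that for all admissible $\delta$,
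\begin{equation}\label{eq:char}
c_1(\delta)/c_2(\delta)\approx\pm\kappa\,\bigl(c_0(\delta)/|c_0(\delta)|\bigr)^m .
\end{equation}
The sign may depend on $\delta$.
\end{lemma}

\begin{proof}
Fix $B\ge1$ and let $B'$ be as in Lemma~\ref{lem:relation}. For $u\in\mathbb S^1$ take elements from Lemma~\ref{lem:dense} at precision $Q^{-B'-1}$, and let $X(u)$ be the product of their values of $\chi$. Put $\phi(u)=X(u)/X(1)$. By Lemma~\ref{lem:relation}, the following hold up to factors $1+O(S^{-B})$:
\[
\phi(uu')=\phi(u)\phi(u'),\qquad\chi(\delta)/\chi(\delta')=\phi\bigl(\theta(\delta)/\theta(\delta')\bigr),
\]
and $\phi(u)=1$ for $|u-1|\le Q^{-B'-1}$.

If $v$ is finite, these factors lie in a subgroup of $\sK^\times$ of diameter $O(S^{-B})$. Modulo this subgroup, $\phi$ is a locally constant homomorphism on the circle, so it is trivial.

If $\sK=\CC$, the logarithm of $\phi(uu')/\phi(u)\phi(u')$ is a $2$-cocycle of size $O(S^{-B})$. Averaging it with an invariant mean shows that $\phi$ agrees with a homomorphism up to a factor $1+O(S^{-B})$. That homomorphism is close to $1$ for $|u-1|\le Q^{-B'-1}$. So it is continuous, and it equals $u^m$ with $m$ tame.

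Thus $\chi/\theta^m$ is constant on admissible elements, up to a factor $1+O(S^{-B})$. By Lemma~\ref{lem:dense}, at most one tame $m$ has this property, so $m$ does not depend on $B$. Take square roots.
\end{proof}

\subsection{The value of $m$}
We first exclude $m=0$. By Lemma~\ref{lem:gp}, fix an admissible $\beta$ among the $\beta_i$. For all but $O(1)$ indices $i$, both $\beta_i$ and $\beta_i\beta$ are admissible. If $m=0$, then~\eqref{eq:char} gives
\[
c_1(\beta_i\beta)c_2(\beta_i)\approx\pm c_1(\beta_i)c_2(\beta_i\beta),
\]
with the same sign for at least $16$ indices. The difference of the two sides is a matrix coefficient of $(\rho_1\otimes\rho_2)(\beta_i)$ at the vector $\rho_1(\beta)e_1\otimes e_2\mp e_1\otimes\rho_2(\beta)e_2$. This vector has norm at least $S^{-O(1)}$, which contradicts Lemma~\ref{lem:gp}. Hence $m\ne0$, and $v$ is Archimedean.

Let $p_1,\ldots,p_4$ be pairwise separated. The three numbers
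\[
R_1^j=[p_1,p_2]_j[p_3,p_4]_j,\quad R_2^j=-[p_1,p_3]_j[p_2,p_4]_j,\quad R_3^j=[p_1,p_4]_j[p_2,p_3]_j
\]
sum to zero, and their ratios give the cross-ratio of the points $\rho_j(p_l)e_j$. By~\eqref{eq:char}, $R_l^1=\kappa^2t_lR_l^2$ with $t_l\approx\pm(R_l^0/|R_l^0|)^m$. So, unless the $t_l$ are all equal,
\begin{equation}\label{eq:plucker}
(R_1^2:R_2^2:R_3^2)=(t_2-t_3:t_3-t_1:t_1-t_2).
\end{equation}

Suppose $m\ne\pm2$, and put $\omega(z)=(z/|z|)^m$. For distinct $z_1,z_2,z_3\in\CC^\times$ and each choice of six signs, consider the equation
\begin{equation}\label{eq:ceva}
\prod_{l\bmod3}|\omega(z_l-z_{l+1})\pm\omega(z_l)|=\prod_{l\bmod3}|\omega(z_l-z_{l+1})\pm\omega(z_{l+1})| .
\end{equation}
We claim that there is a triple, in a fixed compact set of such triples, for which all factors are $\gg1$ and the two sides differ by $\gg1$, whatever the signs.

Suppose $|m|\to\infty$. No nontrivial integer combination of the six angles $\arg z_l$ and $\arg(z_l-z_{l+1})$ is constant. By the Riemann--Lebesgue lemma, the six values of $\omega$ at a random triple equidistribute in $(\mathbb S^1)^6$. The claim follows.

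Suppose $m$ is fixed. By analyticity, it suffices to show that~\eqref{eq:ceva} is not an identity for any choice of signs. For generic $z_3$ the factors involving $z_3$ do not vanish. So it suffices to show that the two factors with $l=1$ have different zero sets in $z_2$. If $|m|\ge3$, the left factor vanishes on a ray from $z_1$ which is not collinear with $0$, and the right factor does not vanish identically there. If $|m|=1$, both zero sets lie on the line through $0$ and $z_1$. The left one is a half-line bounded by $z_1$. The right one is the segment $(0,z_1)$ or its complement. This proves the claim.

Take pairwise separated pointers to $\infty,0,z_1,z_2,z_3$, with precision $o(1/|m|)$. Apply~\eqref{eq:plucker} to the three quadruples $(\infty,0,z_l,z_{l+1})$. For these, $(R_1^0:R_2^0:R_3^0)$ is $(z_l-z_{l+1}:z_{l+1}:-z_l)$ to that precision. The product of the three ratios $|R_2^2/R_3^2|$ telescopes to $1$. So~\eqref{eq:ceva} holds up to $o(1)$ for some choice of signs, contrary to the claim. We conclude that $m=\pm2$.

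\subsection{Conclusion of the proof}
Suppose $m=2$; the case $m=-2$ follows on exchanging $\rho_1$ and $\rho_2$. Consider a pairwise separated quadruple for which the three signs in the $t_l$ agree, and whose cross-ratio for $\rho_0$ is bounded and stays away from $\R$. Then $t_l\approx\pm R_l^0/\overline{R_l^0}$. By~\eqref{eq:plucker}, its cross-ratio for $\rho_1$ equals that for $\rho_0$ up to a negligible error, and its cross-ratio for $\rho_2$ is likewise the complex conjugate.

Each $\beta_i$ is separated from all but at most $45$ of the others. By Ramsey's theorem there is a set $I$ of $100$ indices, with $\beta_ie_0$ in direction $z_i^++o(1)$, such that all pairs from $I$ are separated and have the same sign in~\eqref{eq:char}. No four of the $z_i^+$ are concyclic. So there is a M\"obius transformation $h_1$ such that, for each $p=\beta_i$ with $i\in I$,
\begin{equation}\label{eq:match}
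h_1^{-1}\rho_1(p)e_1\ \text{ is negligibly close to }\ pe_0\ \text{ in }\mathbb S^2 .
\end{equation}

Let $\gamma$ be short. For all but $45$ indices $i\in I$, the element $p=\gamma\beta_i$ satisfies $|\rho_j(p)e_j|\ge S_j^{-O(1)}\|\rho_j(p)\|$ for all $j$. It is then separated from at least $55$ of the $\beta_l$ with $l\in I$, and four of these have the same sign with $p$. The four circles through triples of four non-concyclic points have no common point. So $pe_0$ stays away from one of them. Comparing cross-ratios with that triple gives~\eqref{eq:match} for $p$.

Hence $\gamma^{-1}h_1^{-1}\rho_1(\gamma)h_1$ moves three well separated points negligibly, and so it is negligibly close to the identity. The same argument for $\rho_2$ gives an orientation reversing $h_2$. This is alternative~(2), and Proposition~\ref{prop:main} is proved. \qed

\end{document}
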